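# Eigenvalue multiplicities on closed surfaces are sublinear in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Riemannian metric and every smooth potential on a closed surface of genus $g\ge2$, we prove that the second eigenvalue has multiplicity $O(g/\log^2 g)$. The implied constant is absolute. The best previous bounds were linear in $g$, even for hyperbolic metrics. The same estimate holds for every eigenvalue of fixed index. We also show that a connected graph of bounded degree on $n$ vertices has second eigenvalue multiplicity $O(n/\log^2 n)$, improving the known bound $O(n/\log\log n)$.

## 1. Introduction

Let $\Sigma$ be a closed connected surface, orientable or not, with a smooth Riemannian metric. Put $\gamma=2-\chi(\Sigma)$, so that $\gamma=2g$ if $\Sigma$ is orientable of genus $g$. Let $H=-\operatorname{div}\nabla+V$, with $V$ smooth and real. Write $\lambda_0<\lambda_1\le\lambda_2\le\cdots$ for its eigenvalues and $m_k$ for the multiplicity of $\lambda_k$.

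### Previous results

Cheng [4] bounded $m_k$ in terms of $k$ and the genus. Besson and Nadirashvili improved his bound to
$$m_k\le 2\gamma+2k+1;\tag{1.1}$$
see [3] and [16, Theorem 1.1]. Sévennec [19] proved $m_1\le\gamma+3$ when $\chi(\Sigma)<0$, which is the best known general bound. For hyperbolic Laplacians in large genus, Fortier Bourque and Petri [8] obtained $m_1\le 2g-1$.

Colin de Verdière [5] constructed examples with $m_1$ of order $\sqrt g$ and conjectured an exact maximum of that order. His formula fails in genera 10, 17 and 37 [7]. The order of growth is unknown, and it has remained open whether it is $o(g)$.

Sublinear bounds were known only under additional hypotheses.

* Letrouit and Machado [17] proved $m_1=O(g/\log\log g)$ for Laplacians with pinched negative curvature and injectivity radius bounded below. They treat every fixed index as well. Assuming also a uniform spectral gap, they obtain $m_1=O(g/\log^\alpha g)$ for some $\alpha>0$.
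* He, Wu and Zhang [12] proved $m_1=o(g)$ for hyperbolic surfaces with $o(g)$ short geodesics. They point out that sublinearity was unknown even for hyperbolic surfaces with a pinched pants decomposition.

Stronger estimates for special families of hyperbolic surfaces are surveyed in [12, 17].

For connected graphs of bounded degree on $n$ vertices, Jiang, Tidor, Yao, Zhang and Zhao [15] bounded the multiplicity of the second adjacency eigenvalue by $O(n/\log\log n)$. McKenzie, Rasmussen and Srivastava [18] obtained $n/(\log n)^{1/5-o(1)}$ for regular graphs.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for every closed connected surface, every metric, every potential and every $k\ge1$,*
$$m_k\le C\,k\,\frac{\gamma+2}{\log^2(\gamma+2)}.$$

This settles the sublinearity question. We do not decide whether $m_1=O(\sqrt g)$.

**Theorem 2.** *Consider a finite connected graph with nonempty edge set $\mathcal E$ and maximum degree $\Delta$. Let $H$ be a real symmetric matrix indexed by the vertices, whose off-diagonal entries are negative on edges and zero elsewhere. Then the second smallest eigenvalue of $H$ has multiplicity at most*
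$$2\Delta+C\,\frac{|\mathcal E|}{\log^2(|\mathcal E|+1)},$$
*with $C$ absolute. In particular, the second largest adjacency eigenvalue of a connected graph on $n$ vertices has multiplicity $O_\Delta(n/\log^2n)$.*

### Method

One step of our proof resembles the truncation argument of Hide [13], which builds on Gamburd [9]. Hide uses positivity to discard the part of the spectrum he cannot control. He integrates the resulting pre-trace inequality over a truncated surface, on which the geometry is manageable and the low eigenfunctions retain a definite share of their mass.

An arbitrary metric has no preferred truncation, so we construct one from the eigenfunctions. We use the density $\sum u_j^2$ of the ground state and the eigenspace, in a suitably chosen basis, to define a new metric and measure. For these, almost all the mass lies in $O(k)$ bands of bounded width. We discard the rest of the surface and apply positivity to truncated eigenfunctions on the bands.

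The change of metric uses exact equality of eigenvalues. Some step must do so. Hyperbolic surfaces can have $g-1$ eigenvalues in an arbitrarily narrow window above $\lambda_1$ [17, Proposition 1.3]. For graphs, $n/\log\log n$ is sharp for approximate multiplicities [11].

We borrow radial isotropic position [2, 6], the spanning-tree technique behind separator theorems [10], the trace argument for small-set expansion [1], and an argument of van der Holst [14].

**Conventions.** Test functions are Lipschitz. Quadratic forms of vector-valued functions are summed over coordinates, and pointwise norms of tensors are Hilbert–Schmidt norms. We write $m=m_k$ and $\ell=\log m$. The phrase "$m$ is large" means that $m$ exceeds an absolute constant.

## 2. A normal form

Assume $m\ge3$. Subtract $\lambda_k$ from $V$, so that $E=\ker H$ has dimension $m$ and $H$ has at most $k$ negative eigenvalues. Let $\psi>0$ be the $L^2$-normalized ground state. Then $H\psi=-\beta\psi$ with $\beta>0$. Put
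$$B(a,b)=-\int_\Sigma\big(\langle\nabla a,\nabla b\rangle+Vab\big)\,d\mathrm{vol}.$$

For $s_0>0$ and a tuple $u$ of elements of $E$, define
$$U=(s_0\psi,u),\qquad \varphi=|U|>0,\qquad F=U/\varphi=(F_0,F_1,\dots).$$
Differentiating $\varphi^2=|U|^2$ twice gives $\varphi H\varphi=\langle U,HU\rangle-\varphi^2|\nabla F|^2$. Hence
$$H\varphi=-q\varphi,\qquad q=|\nabla F|^2+\beta F_0^2>0.\tag{2.1}$$
In particular, $B(\varphi,b)=\int q\varphi b\,d\mathrm{vol}$ is increasing in $b$. So is $B(\psi,b)$.

**Lemma 3.** *There are $s_0>0$, a basis $u$ of $E$, and $c>0$ such that the measure $d\mu=cq\varphi^2\,d\mathrm{vol}$ satisfies*
$$\int F_0^2\,d\mu=1,\qquad \int F_iF_j\,d\mu=\delta_{ij}\quad(1\le i,j\le m).$$

*Proof.* Fix an $L^2(d\mathrm{vol})$-orthonormal basis $v$ of $E$ and write $u=Av$. We minimize $\Phi(s_0,A)=B(\varphi,\varphi)$ subject to $s_0\det A=1$. Constants in this proof may depend on $H$.

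Let $s_1\ge\dots\ge s_m$ be the singular values of $A$. For some orthonormal basis $w_1,\dots,w_m$ of $E$,
$$\varphi^2=s_0^2\psi^2+\sum_i s_i^2w_i^2.$$
Monotonicity gives $\Phi\ge s_0B(\varphi,\psi)\ge\beta s_0^2$.

Let $\varphi',F',q'$ be associated with the tuple $(s'\psi,w_1,w_2)$, where $s'=\min(1,s_0/s_2)$. Then $\varphi\ge s_2\varphi'$ and $\varphi\ge s_1|w_1|$. Also
$$q'\ge|F_1'\nabla F_2'-F_2'\nabla F_1'|^2=\varphi'^{-4}\,|w_1\nabla w_2-w_2\nabla w_1|^2,$$
and $\varphi'$ is bounded above uniformly. Therefore
$$\Phi\ge s_2B(\varphi,\varphi')\ge s_1s_2B(|w_1|,\varphi')\ge c's_1s_2\int|w_1|\,|w_1\nabla w_2-w_2\nabla w_1|^2\,d\mathrm{vol}.$$
The last integral is positive. Otherwise $w_2/w_1$ would be constant on some open set, contrary to unique continuation. By compactness of the set of orthonormal pairs in $E$, we get $\Phi\ge c''s_1s_2$ with $c''>0$.

On a sublevel set of $\Phi$, both $s_0$ and $s_1s_2$ are thus bounded, and
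$$1\le s_0s_1s_2^{m-1}\le C's_1^{2-m}.$$
Since $m\ge3$, this bounds $s_1$ above, and then $s_0=1/\det A$ is bounded below. Sublevel sets are therefore compact, and a minimizer exists.

At a minimizer, replace $U$ by $e^{tS}U$, where $S$ is symmetric, traceless and block diagonal with blocks of sizes $1$ and $m$. This preserves the constraint. At $t=0$ we have $\dot\varphi=\varphi\langle SF,F\rangle$, so
$$0=B(\varphi,\dot\varphi)=\int\langle SF,F\rangle\,q\varphi^2\,d\mathrm{vol}.$$
As this holds for every such $S$, the lemma follows. ∎

**From now on, the metric is multiplied by $q$, and integrals, $L^2$ norms and $L^2$ inner products refer to $\mu$.** Then
$$|F|=1,\qquad|\nabla F|\le1,\qquad M:=\mu(\Sigma)=m+1.$$
Let $L\ge0$ be the weighted Laplacian with quadratic form $\int|\nabla h|^2$. By (2.1) and integration by parts,
$$Q(h):=\int\big(|\nabla h|^2-h^2\big)=-cB(\varphi h,\varphi h).$$
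So $LF_i=F_i$ for $i\ge1$, and $L$ has at most $k$ eigenvalues below $1$.

Let $(e_j)$ be an orthonormal basis of eigenfunctions for the eigenvalues below $1$, and let $\Pi$ be the projection onto their span. Put $\sigma=(\sum_je_j^2)\mu$, so that $\sigma(\Sigma)\le k$. The spectral theorem and Cauchy–Schwarz give
$$Q(h)\ge-\|\Pi h\|^2,\qquad \langle h,e^{-tL}h\rangle\le e^{-t}\|h\|^2+\|\Pi h\|^2\quad(t\ge 0),\tag{2.2}$$
$$\|\Pi h\|^2\le\sigma(\{h\ne0\})\,\|h\|^2.\tag{2.3}$$

**Until Section 6, assume that $m$ is large and $k\le m^{1/4}$.**

Rotate $F_1,\dots,F_m$ so that the matrix $(\int F_iF_j\,d\sigma)$ is diagonal. Its trace is at most $k$, so at most $k\sqrt m\le m^{3/4}$ diagonal entries exceed $m^{-1/2}$. Discard the corresponding coordinates, and discard $F_0$. The remaining coordinates form a map $f:\Sigma\to\mathbb R^r$, with $r\le m$, that has the following properties.

* **(N1)** $Lf=f$, and $\int\langle p,f\rangle^2=|p|^2$ for all $p\in\mathbb R^r$.
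* **(N2)** $|f|\le1$, $|\nabla f|\le1$, and $|\nabla|f||^2\le1-|f|^2$ almost everywhere.
* **(N3)** $\int(1-|f|^2)=M-r\le m^{3/4}+1$.
* **(N4)** $\int\langle p,f\rangle^2\,d\sigma\le m^{-1/2}|p|^2$ for all $p\in\mathbb R^r$.

To see the last part of (N2), write $|f|=\cos\omega$, where $\sin\omega$ is the norm of the discarded coordinates. Then $|\nabla\omega|^2=|\nabla\cos\omega|^2+|\nabla\sin\omega|^2\le|\nabla F|^2\le1$.

Fix the absolute constants
$$\kappa=\tfrac1{100},\qquad \tau=\kappa/8,\qquad\delta=\tau^3/500.$$
Call a finite set $P$ of unit vectors in $\mathbb R^r$ a *cover* if
$$\mu\{x:\operatorname{dist}(f(x),P)>\tau\}\le\tau M.$$
Theorem 1 will follow from two opposing estimates, in which $c_1,C_1,c_2$ are positive absolute constants.

**Proposition A.** *If $k(\gamma+k)\le c_1m\ell^2$, there is a cover with $|P|\le C_1k(\gamma+k)$.*

**Proposition B.** *Every cover satisfies $|P|\ge c_2m\ell^2$.*

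## 3. Truncated eigenfunctions

For a subspace $W\subset\mathbb R^r$, let $f_W(x)$ be the orthogonal projection of $f(x)$ onto $W$.

**Lemma 4.** *Suppose $d=\dim W\le m^{1/5}$. There is a Lipschitz function $0\le\theta\le1$, equal to $1$ where $|f_W|\ge m^{-1/20}$, such that $G=\theta f_W$ satisfies*
$$Q(|G|)\le Q(G)\le\frac{400d}{\ell^2},\qquad \big\|\Pi|G|\big\|^2\le\frac d{\ell^2}.$$

*Proof.* Take
$$\theta=\min\Big\{1,\Big(2+\frac{20\log|f_W|}{\ell}\Big)_+\Big\}.\tag{3.1}$$
It vanishes where $|f_W|\le m^{-1/10}$. By (N1), $Lf_W=f_W$ and $\int|f_W|^2=\int|\nabla f_W|^2=d$. Integration by parts gives
$$Q(G)=\int|f_W|^2|\nabla\theta|^2\le\frac{400}{\ell^2}\int|\nabla f_W|^2=\frac{400d}{\ell^2}.$$
Also $Q(|G|)\le Q(G)$, because $|\nabla|G||\le|\nabla G|$. By (N4),
$$\sigma(\{G\ne0\})\le m^{1/5}\int|f_W|^2\,d\sigma\le d\,m^{-3/10}\le m^{-1/10}\le\ell^{-2}.$$
Now apply (2.3). ∎

## 4. Proof of Proposition A

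### Cutting the surface into cells

**Lemma 5.** *There are a point $o\in\Sigma$ and a decomposition of $\Sigma$ into $N\le2\gamma+k/\delta+1$ closed polygonal cells with disjoint interiors, with the following properties. Write $\rho=\operatorname{dist}(o,\cdot)$. For every cell $D$:*

1. *$\sigma(D)\le8\delta$;*
2. *for every interval $J$ of length $R$, the set $\partial D\cap\rho^{-1}(J)$ is contained in at most 27 arcs, each of length at most $R+1$.*

*Proof.* Take a triangulation by convex geodesic triangles of diameter at most $1/4$ and $\sigma$-measure at most $\delta$. Fix a vertex $o$, and draw a minimizing geodesic from $o$ to every other vertex. These geodesics cut the triangles into convex polygons. Triangulate each polygon by coning from an interior point.

Every vertex of the refined triangulation is joined to an original vertex by an edge path of length at most $3/4$: follow a cone edge, then a drawn geodesic, then an original side. So every vertex $v$ is joined to $o$ by an edge path of length at most $\rho(v)+1$.

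Let $T$ be a shortest-path spanning tree of the refined 1-skeleton, rooted at $o$. If $x$ lies at arclength $t$ along a path in $T$ from $o$, the triangle inequality gives $\rho(x)\le t\le\rho(x)+1$. The part of such a path in $\rho^{-1}(J)$ therefore lies in an arc of length at most $R+1$.

Form the dual graph whose vertices are the triangles and whose edges cross the edges not in $T$. It is connected, since $\Sigma\setminus T$ is connected. By Euler's formula, deleting $\gamma$ suitable edges leaves a spanning tree $T^*$. Root $T^*$ at a leaf, so that each vertex has at most two children.

Give each triangle $z$ the weight
$$\sigma(z)/\delta+\#\{\text{deleted edges at }z\}.$$
Each weight is at most $4$, and the total weight is at most $k/\delta+2\gamma$.

Working from the leaves towards the root, define the *load* of $z$ as its weight plus a contribution from each child. The contribution is $1$ if the edge to that child has been cut, and is the child's load otherwise. If $z$ is not the root and its load is at least $2$, cut the edge to its parent. Every load is then at most $8$.

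The cells are the unions of triangles corresponding to the $N$ resulting components. The load at the top of a component equals its total weight plus the number of cut edges immediately below it. Summing over components gives
$$2(N-1)\le k/\delta+2\gamma+(N-1),$$
which is the bound on $N$. The bound on loads gives property 1. It also shows that each component meets at most nine deleted or cut edges.

Thus $\partial D$, as a cycle modulo $2$, has at most nine edges outside $T$. It is the sum of the corresponding fundamental cycles, so it lies in the union of at most nine edges and eighteen paths in $T$ from $o$. This gives property 2. ∎

### Truncating the surface

For $i\in\mathbb Z$, define a band and a cutoff by
$$Z_i=\{i\le\delta\rho<i+1\},\qquad \zeta_i=\big(1-\operatorname{dist}(\delta\rho,[i,i+1])\big)_+.$$
Then $\zeta_i=1$ on $Z_i$. Moreover $\sum_i\zeta_i^2\le3$ and $\sum_i|\nabla\zeta_i|^2\le3\delta^2$ almost everywhere.

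Let $I=\{i:Q(\zeta_i)<0\}$. For distinct indices congruent modulo $3$, the sets $\{\zeta_i>0\}$ are disjoint. Since $Q$ has index at most $k$, it follows that $|I|\le3k$. The other bands carry little mass:
$$\sum_{i\notin I}\mu(Z_i)\le\sum_{i\notin I}\int\zeta_i^2\le\sum_{i\notin I}\int|\nabla\zeta_i|^2\le3\delta^2M.\tag{4.1}$$

### The estimate on one cell

Fix $i\in I$ and a cell $D$. By Lemma 5, the set $\partial D\cap\operatorname{supp}\zeta_i$ is covered by at most $d_0$ balls of radius $\delta$, where $d_0$ is absolute. Let $W=W(D,i)$ be the span of the values of $f$ at their centres. Since $f$ is 1-Lipschitz, $|f-f_W|\le\delta$ on that set.

Take $G$ from Lemma 4, and put
$$a=|G|,\qquad b=b_i=\zeta_i\,(|f|-2\delta)_+.$$
On $\partial D\cap\operatorname{supp}\zeta_i$ we have $a\ge|f_W|-m^{-1/20}\ge|f|-2\delta$. Hence $b\le a$ on all of $\partial D$, and
$$h=a+\mathbf 1_D\,(b-a)_+$$
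is Lipschitz. It equals $b$ on $D\cap\{b>a\}$ and equals $a$ elsewhere. Therefore
$$Q(h)\le Q(a)+\int_D|\nabla b|^2-\int_D(b^2-a^2)_+.$$
On the other hand, (2.2) and (2.3) give
$$Q(h)\ge-2\|\Pi a\|^2-2\sigma(D)\int_Db^2.$$
Combining these with Lemmas 4 and 5 yields
$$\int_D(b^2-a^2)_+\le\frac{402d_0}{\ell^2}+\int_D\big(|\nabla b|^2+16\delta\zeta_i^2\big).\tag{4.2}$$

### Summing over cells

Since $a\le|f_W|$, on $D\cap Z_i$ we have
$$1-|f_W|^2\le(1-b^2)+(b^2-a^2)_+\le1-|f|^2+4\delta+(b^2-a^2)_+.$$
By (N2),
$$\sum_i|\nabla b_i|^2\le6\delta^2+6(1-|f|^2).$$
Summing (4.2) over the at most $3kN$ pairs $(D,i)$ gives
$$\sum_{D}\sum_{i\in I}\int_{D\cap Z_i}\big(1-|f_{W(D,i)}|^2\big)\le\frac{1206\,d_0kN}{\ell^2}+7(M-r)+58\delta M\le60\delta M.\tag{4.3}$$
The last step holds if $c_1$ is small enough, by (N3) and the bound on $N$.

Choose a $\tau/2$-net of size at most $(5/\tau)^{d_0}$ in the unit sphere of each $W(D,i)$. Let $P$ be the union of these nets. Then $|P|\le C_1k(\gamma+k)$.

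Suppose that $x\in D\cap Z_i$ with $i\in I$, and that $1-|f_W(x)|^2\le\tau^2/8$. At this point,
$$\Big|f-\frac{f_W}{|f_W|}\Big|^2\le2(1-|f_W|)\le\frac{\tau^2}4,$$
so $\operatorname{dist}(f(x),P)\le\tau$. By (4.1), (4.3) and Markov's inequality, all other points have total mass at most
$$\big(3\delta^2+480\delta/\tau^2\big)M\le\tau M.$$
Thus $P$ is a cover. ∎

## 5. Proof of Proposition B

Let $P=\{p_1,\dots,p_n\}$ be a cover. We may assume $n\le m\ell^2$.

Put $t=1/8$, and define a measure $\pi$ on $\Sigma\times\Sigma$ by
$$\int a(x)b(y)\,d\pi=\langle a,e^{-tL}b\rangle.$$
It is nonnegative and symmetric, and both its marginals are $\mu$. Set
$$K(x,y)=\langle f(x),f(y)\rangle,\qquad\Omega=\{(x,y):\kappa\le K(x,y)\le1-\kappa\}.$$

### Step 1. The set Ω has large measure

By (N1), $\int K\,d\pi=e^{-t}r\ge(1-t)r$. Put $X=f\otimes f$. Since $e^{-s}\le1-s+s^2/2$ for $s\ge0$,
$$\int K^2\,d\pi=\langle X,e^{-tL}X\rangle\le\|X\|^2-t\|\nabla X\|^2+\tfrac12t^2\|LX\|^2.$$
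We have $\|X\|^2\le r$, and by (N2),
$$|\nabla X|^2\ge2|f|^2|\nabla f|^2\ge2|\nabla f|^2-2(1-|f|^2).$$
In an orthonormal frame, $LX=2f\otimes f-2\sum_{j=1}^2\partial_jf\otimes\partial_jf$. Hence $|LX|^2\le4|f|^4+4|\nabla f|^4$, and $\|LX\|^2\le8r$. These estimates and (N3) give
$$\int(K-K^2)\,d\pi\ge(t-4t^2)r-2t(M-r)=\frac r{16}-\frac{M-r}4\ge\frac M{20}.$$
The integrand is at most $1/4$ on $\Omega$ and at most $\kappa$ elsewhere. Therefore
$$\pi(\Omega)\ge4\big(\tfrac1{20}-\kappa\big)M=\tfrac4{25}M.\tag{5.1}$$

### Step 2. A finite weighted graph

Partition $\{\operatorname{dist}(f,P)\le\tau\}$ into measurable sets $R_1,\dots,R_n$ with $|f-p_i|\le\tau$ on $R_i$. Keep only the indices for which
$$\mu_i:=\mu(R_i)\ge\tau M/n.$$
The retained sets cover $\Sigma$ apart from mass at most $2\tau M$. For retained indices, put
$$w_{ij}=\pi\big(\Omega\cap(R_i\times R_j)\big),\qquad \mathcal A_{ij}=\frac{w_{ij}}{\sqrt{\mu_i\mu_j}}.$$
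The weights are symmetric. By (5.1),
$$\sum_jw_{ij}\le\mu_i,\qquad\sum_{i,j}w_{ij}\ge\big(\tfrac4{25}-4\tau\big)M\ge\frac M{10}.\tag{5.2}$$

Call $i$ and $j$ adjacent if $w_{ij}>0$. Each $f(R_i)$ has diameter at most $2\tau$, so adjacency implies
$$K\ge\kappa-4\tau=\kappa/2\quad\text{on }R_i\times R_j.\tag{5.3}$$
By (N1), $\int K(x,y)^2\,d\mu(y)\le1$ for every $x$. The neighbours of any index therefore have total mass at most $4/\kappa^2$. So every degree is at most
$$\frac{4n}{\kappa^2\tau M}=O(\ell^2).\tag{5.4}$$

### Step 3. Small principal submatrices have small norm

Let $S$ be a set of at most $m^{1/5}$ retained indices. Apply Lemma 4 to $W=\operatorname{span}\{p_i:i\in S\}$. The inequality $e^{-t\lambda}\ge e^{-t}(1-t(\lambda-1))$ gives
$$\langle G,e^{-tL}G\rangle\ge e^{-t}\|G\|^2-te^{-t}Q(G).$$
Subtract this from the second inequality of (2.2), applied to $|G|$. We obtain
$$\int\Big(|G(x)||G(y)|-\langle G(x),G(y)\rangle\Big)d\pi\le te^{-t}Q(G)+\big\|\Pi|G|\big\|^2\le\frac{51|S|}{\ell^2}.\tag{5.5}$$

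The integrand is nonnegative everywhere. On $R_i$ with $i\in S$, we have $|f_W|\ge1-\tau$ and $|f-f_W|\le\tau$. In particular $G=f_W$ there. So on $\Omega\cap(R_i\times R_j)$ with $i,j\in S$, the integrand is at least
$$(1-\tau)^2-K-\tau^2\ge\kappa-2\tau\ge\kappa/2.$$
Consequently
$$\sum_{i,j\in S}w_{ij}\le\frac{102|S|}{\kappa\ell^2}\le\alpha\sum_{i\in S}\mu_i,\qquad\text{where }\ \alpha:=\frac{102\,n}{\kappa\tau M\ell^2}.\tag{5.6}$$

Let $h$ be a real vector supported on $S$. Apply (5.6) to the sets $\{i:h_i^2>s\}$ and integrate over $s>0$. This gives
$$\sum_{i,j}w_{ij}\min(h_i^2,h_j^2)\le\alpha\sum_i\mu_ih_i^2.$$
By (5.2), the same sum with $\max$ in place of $\min$ is at most $2\sum_i\mu_ih_i^2$. Cauchy–Schwarz now yields
$$\sum_{i,j}w_{ij}|h_ih_j|\le\sqrt{2\alpha}\,\sum_i\mu_ih_i^2.$$
Thus every principal submatrix of $\mathcal A$ of size at most $m^{1/5}$ has operator norm at most $\sqrt{2\alpha}$.

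### Step 4. The trace

Let $\nu=\lceil\log\ell\rceil$. By (5.4), a ball of radius $\nu$ in the graph has at most $\exp(O(\log^2\ell))\le m^{1/5}$ vertices. A closed walk of length $2\nu$ stays in the ball of radius $\nu$ about its starting point. Step 3 therefore gives $(\mathcal A^{2\nu})_{ii}\le(2\alpha)^\nu$. Since $n\le m\ell^2\le me^{2\nu}$,
$$\operatorname{tr}\mathcal A^{2\nu}\le m\,(2e^2\alpha)^\nu.\tag{5.7}$$

Let $\bar f_i$ be the mean of $f$ on $R_i$, and let $Y$ be the matrix with rows $\sqrt{\mu_i}\,\bar f_i$. Jensen's inequality and (N1) show that $Y$ has operator norm at most $1$. So $YY^{\mathsf T}$ has at most $m$ nonzero eigenvalues, all in $(0,1]$. By (5.2) and (5.3),
$$\operatorname{tr}(\mathcal AYY^{\mathsf T})=\sum_{i,j}w_{ij}\langle\bar f_i,\bar f_j\rangle\ge\frac{\kappa M}{20}.$$
Hölder's inequality for Schatten norms and (5.7) give
$$\frac{\kappa M}{20}\le\big(\operatorname{tr}\mathcal A^{2\nu}\big)^{1/(2\nu)}\,m^{1-1/(2\nu)}\le em\sqrt{2\alpha}.$$
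Hence $\alpha$ is bounded below by a positive absolute constant. By the definition of $\alpha$, this means $n\ge c_2m\ell^2$. ∎

## 6. Proof of Theorem 1

Here $C$ denotes absolute constants.

Suppose that $m$ is large and $k\le m^{1/4}$. Either the hypothesis of Proposition A fails, or Proposition B applies to the cover it provides. In both cases $m\ell^2\le Ck(\gamma+k)$. Since $k^2\le\sqrt m$, the term $Ck^2$ can be absorbed into the left side, giving
$$m\log^2m\le Ck\gamma.\tag{6.1}$$

Suppose instead that $k>m^{1/4}$. By (1.1), either $m\le5k$ or $m\le5\gamma$. In the second case (6.1) holds again, because $\log^2m\le Cm^{1/4}\le Ck$.

So in every case, either $m\le Ck$ or (6.1) holds. The theorem is immediate if $m\le Ck$ or $m\le\sqrt{\gamma+2}$. Otherwise $\log m\ge\frac12\log(\gamma+2)$, and the theorem follows from (6.1). ∎

## 7. Proof of Theorem 2

Shift $H$ so that its second smallest eigenvalue is $0$. Put $E=\ker H$, $m=\dim E$ and $\ell=\log m$. We may assume that $m$ is large and $m>2\Delta$. As in Section 6, it suffices to prove $m\ell^2\le C|\mathcal E|$.

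Write $H_{xy}=-c_{xy}$ on edges, and put $B(a,b)=-\langle a,Hb\rangle$ with the standard inner product. By Perron–Frobenius, there is a positive unit vector $\psi$ with $H\psi=-\beta\psi$ and $\beta>0$. Moreover,
$$h\perp\psi\ \Longrightarrow\ B(h,h)\le0,\ \text{ with equality only if }Hh=0.\tag{7.1}$$

For $s_0\ge0$ and a tuple $u$ from $E$, put $U=(s_0\psi,u)$ and $\varphi=|U|$. The analogue of (2.1) is
$$-\varphi(x)(H\varphi)(x)=\beta s_0^2\psi(x)^2+\sum_{y\sim x}c_{xy}\big(\varphi(x)\varphi(y)-\langle U(x),U(y)\rangle\big).\tag{7.2}$$
It shows that $H\varphi\le0$ where $\varphi>0$, and this is obvious where $\varphi=0$. So $B(\varphi,\cdot)$ is again increasing.

### A substitute for unique continuation

*Claim.* If $w_1,\dots,w_{\Delta+1}\in E$ are orthonormal and $\varphi'=(\sum_iw_i^2)^{1/2}$, then $B(|w_1|,\varphi')>0$.

We first show that $B(\varphi',\varphi')>0$. Otherwise every term in (7.2) vanishes for this tuple. Then $H\varphi'=0$ on the support of $\varphi'$, and the direction of $(w_1,\dots,w_{\Delta+1})$ is constant on each connected component of that support. By linear independence, there are at least $\Delta+1$ components.

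Let $\varphi_j'$ be the restriction of $\varphi'$ to the $j$th component, extended by zero. Then $B(\varphi_i',\varphi_j')=0$ for all $i,j$. For each $j>1$, choose $t>0$ with $\varphi_1'-t\varphi_j'\perp\psi$. By (7.1), this vector lies in $\ker H$.

By connectedness, some vertex outside the support is adjacent to the first component. Evaluating $H(\varphi_1'-t\varphi_j')=0$ at this vertex shows that it is adjacent to every component. This contradicts the degree bound.

Now choose $t>0$ with $|w_1|-t\varphi'\perp\psi$. By (7.1) and (7.2),
$$2tB(|w_1|,\varphi')\ge B(|w_1|,|w_1|)+t^2B(\varphi',\varphi')>0.$$
This proves the claim.

### Normalization

Minimize $\Phi=B(\varphi,\varphi)$ as in Lemma 3. As before, $\Phi\ge\beta s_0^2$. Since $\varphi\ge s_{\Delta+1}\varphi'$ and $\varphi\ge s_1|w_1|$, the claim and compactness give $\Phi\ge c's_1s_{\Delta+1}$. On a sublevel set,
$$1\le s_0\,s_1^{\Delta}\,s_{\Delta+1}^{m-\Delta}\le C's_1^{2\Delta-m}.$$
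As $m>2\Delta$, a minimizer exists. The same first variation gives the conclusion of Lemma 3 for $F=U/\varphi=(F_0,f)$ and the positive measure $\mu(x)=-c\,\varphi(x)(H\varphi)(x)$.

Put $\hat c_{xy}=c\,c_{xy}\varphi(x)\varphi(y)$. Then
$$Q(h):=\sum_{xy\in\mathcal E}\hat c_{xy}|h(x)-h(y)|^2-\int|h|^2\,d\mu=-cB(\varphi h,\varphi h).$$
The associated weighted Laplacian $L$ satisfies $Lf=f$ and $LF_0\le F_0$. Its only eigenfunctions with eigenvalue below $1$ are the constants. Hence
$$Q(h)\ge-\frac{(\int h\,d\mu)^2}{m+1},\qquad\sum_{xy\in\mathcal E}\hat c_{xy}|F(x)-F(y)|^2\ge m.\tag{7.3}$$

### The energy of one edge

Fix an edge $xy$. Put $W=\operatorname{span}\{f(x),f(y)\}$ and $Z=(F_0,f_W)$. Then $\int|Z|^2\,d\mu\le3$, and $\langle Z,(L-1)Z\rangle\le0$ at every vertex. In particular,
$$\sum_{zz'\in\mathcal E}\hat c_{zz'}|Z(z)-Z(z')|^2\le3.$$

Define $\theta$ by (3.1) with $|Z|$ in place of $|f_W|$, and put $G=\theta Z$. Expanding the square gives
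$$Q(G)=\sum_{zz'\in\mathcal E}\hat c_{zz'}\langle Z(z),Z(z')\rangle\big(\theta(z)-\theta(z')\big)^2+\int\theta^2\langle Z,(L-1)Z\rangle\,d\mu.$$
For $a,b>0$ we have $ab(\log a-\log b)^2\le(a-b)^2$. It follows that $Q(G)\le1200/\ell^2$.

Also $\int|G|\,d\mu\le m^{1/10}\int|Z|^2\,d\mu\le3m^{1/10}$. By (7.3), $Q(|G|)\ge-1/\ell^2$ for large $m$.

Every edge contributes nonnegatively to $Q(G)-Q(|G|)$. At $x$ and $y$ we have $G=F$ and $|G|=1$. Therefore
$$\hat c_{xy}|F(x)-F(y)|^2\le Q(G)-Q(|G|)\le\frac{1201}{\ell^2}.$$
Summing over all edges and using (7.3) gives $m\ell^2\le1201\,|\mathcal E|$.

The statement about adjacency eigenvalues follows by taking $H$ to be minus the adjacency matrix. ∎
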